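\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[authoryear,square,semicolon]{natbib}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}

\title{Rational Spherical Designs Exist in Every Dimension and Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study spherical $t$-designs in $\R^d$ whose points have rational coordinates. Whether they exist for all $d$ and $t$ was left open by \citet{cui2019}.
Our main result is that they do, with at most $\exp(O_d(t^d\log^2t))$ points.
Our second result determines their possible sizes, up to finitely many exceptions: these are the multiples of an integer $N_0(d,t)$.
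This integer is $1$ for $d\ge5$, is $2^{\Theta(t)}$ for $d=3,4$, and is $t^{t+o(t)}$ for $d=2$.
Exponential size is therefore unavoidable for $d\le4$, although designs with real coordinates need only polynomially many points.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Weighted and unweighted designs are two ways of replacing integration over a sphere by a finite sum.
A weighted design may give each of its points a different positive weight.
A \emph{spherical $t$-design}, in the sense of \citet{delsarte1977}, may not. It is a nonempty finite \emph{set} of unit vectors on which every polynomial of degree at most $t$ has the same average as on the sphere.
Call such a design \emph{rational} if all coordinates of its points are rational. Two questions present themselves:
\begin{itemize}
\item the \textsc{Existence} problem: is there a rational $t$-design in $\R^d$ for every $d\ge2$ and every $t$?
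\item the \textsc{Size} problem: which integers are the sizes of such designs?
\end{itemize}

Over the reals, designs of every sufficiently large size exist \citep{seymour1984}, and $O_d(t^{d-1})$ points are enough \citep{bondarenko2013}.
These proofs move points continuously and give no control over the arithmetic of the coordinates.
Over the rationals, weighted designs go back to \citet{hilbert1909}, but clearing their denominators produces repeated points.
A repeated point cannot be traded for distinct points with the same average, because it is an extreme point of the ball.
The \textsc{Existence} problem was left open in \citep{cui2019,xiang2022} and, to our knowledge, has remained open even on the circle.

In this paper, we solve the \textsc{Existence} problem, and we solve the \textsc{Size} problem for all large sizes.
The answer to the second differs sharply from the real case. For instance, the regular pentagon is a $4$-design, but the size of any rational $4$-design on the circle is a multiple of $1152$ (Section~\ref{sec:size-overview}).

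Our reweighting step follows the approach by which \citet{cheval2026} obtain exact rational correlated equilibria in extensive-form games.
They use an approximate solution only to fix a support. Once its error is below a threshold determined by the input, a rational linear program supplies exact weights.
They also replace a product distribution, one factor at a time, by a distribution of smaller support that has the same expectations of finitely many features.
We use the first step to obtain integer weights. Our removal of the weights resembles the second, except that exchanging factors with equal features \emph{enlarges} the support until every weight is $1$.

\subsection*{Related Work}

\paragraph{Designs with restricted coordinates.}
\citet{cui2019} construct rational designs on intervals and on rational convex polytopes.
On spheres they obtain weighted rational designs, and unweighted designs after adjoining square roots.
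\citet{xiang2022} gives explicit spherical designs with algebraic coordinates.
These are the closest results to ours.

\paragraph{From approximate to exact weights.}
That a good approximation can be reweighted exactly is also known for quadrature on well-distributed points of the sphere \citep{mhaskar2001}, for permutations and finite group actions \citep{alon2013}, and for unitary ensembles \citep{du2026}.
All of these results produce weights.
Our Theorem~\ref{thm:reweight} is of the same kind, and we claim no novelty for it. The new step is the removal of the weights in Theorem~\ref{thm:split}.

\paragraph{Equal power sums.}
To remove the weights we use disjoint sets of rational rotations with equal power sums.
We find them by the counting argument familiar from the Prouhet--Tarry--Escott problem \citep{wright1935}, and we combine them as in the binary construction of \citet{prouhet1851}.

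\paragraph{Divisibility conditions.}
For block designs with repeated blocks, \citet{graver1973} and \citet{wilson1973} solve the equations over the integers first and restore positivity afterwards. We do the same in Section~\ref{sec:sizes}.
\citet{kuperberg2017} show that divisibility is the only obstruction to unweighted designs in a wide range of sizes, in certain finite spaces with a transitive symmetry group. Their theorem does not apply to the infinite set of rational points of a sphere.
An exponential $2$-adic obstruction like ours occurs in the Hilbert--Kamke problem \citep{arkhipov1984}.

\subsection{Overview of Main Results}
Throughout, $d\ge2$ is the dimension of the ambient space and $t\ge2$ is the strength. Logarithms without a base are natural, and constants in $O_d(\cdot)$ depend only on $d$.

\begin{theorem}\label{thm:main-existence}
For all $d$ and $t$ there is a rational spherical $t$-design in $\R^d$. It can be chosen with at most $\exp(O_d(t^d\log^2t))$ points.
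\end{theorem}

\begin{corollary}\label{cor:hilbert}
For all $d$ and $k\ge1$ there are distinct vectors $a_1,\dots,a_N\in\Z^d$, all of the same integer length, and a rational $C>0$ such that
$\sum_{j}\langle a_j,y\rangle^{2k}=C|y|^{2k}$ for all $y\in\R^d$.
\end{corollary}

The second result concerns the integer $N_0(d,t)$ defined in \eqref{eq:N0} by conditions at each prime.

\begin{theorem}\label{thm:main-size}
The size of every rational $t$-design in $\R^d$ is a multiple of $N_0(d,t)$, and every sufficiently large multiple is the size of one. Moreover:
\begin{enumerate}
\item if $d\ge5$, then $N_0(d,t)=1$;
\item if $d\in\{3,4\}$, then $N_0(d,t)=2^e$ with $\lfloor t/10\rfloor\le e\le4t+1$;
\item if $d=2$, then $\log N_0(2,t)=t\log t+O(t)$.
\end{enumerate}
\end{theorem}

Thus the theorem of \citet{seymour1984} on designs of all large sizes holds over $\Q$, for every strength, exactly when $d\ge5$.
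We do not determine the smallest size of a rational design, and we do not quantify the words ``sufficiently large''.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{The sphere and its rational points.}
For a field $K\supseteq\Q$, put $|x|^2=x_1^2+\dots+x_d^2$ and $S(K)=\{x\in K^d:|x|^2=1\}$.
Write $X=S(\Q)$. The \emph{denominator} of $x\in X$ is the least positive integer $q$ with $qx\in\Z^d$.
The map
\begin{equation}\label{eq:stereo}
\xi(u)=\frac{(2u,\;1-|u|^2)}{1+|u|^2}\qquad(u\in K^{d-1},\ |u|^2\ne-1)
\end{equation}
takes every value $x\in S(K)$ with $x_d\ne-1$, namely at $u=(x_1,\dots,x_{d-1})/(1+x_d)$.
Applying this to $x$ or to $-x$ shows that $X$ is dense in $S(\R)$ and in $S(\Q_p)$ for every prime $p$.

\paragraph{Polynomials and their means.}
Let $\sigma(f)$ be the mean of $f$ over $S(\R)$, and let $\|f\|$ be the maximum of $|f|$ there.
The mean of a monomial is zero if some exponent is odd. Otherwise, with $k=\sum_ja_j$, it is \citep{folland2001}
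\begin{equation}\label{eq:moments}
\sigma(x_1^{2a_1}\cdots x_d^{2a_d})=\frac{\prod_j(2a_j-1)!!}{d(d+2)\cdots(d+2k-2)}.
\end{equation}

Let $P_K$ be the space of functions $X\to K$ given by polynomials over $K$ of degree at most $t$, and put $D=\dim P_\Q$.
Eliminating $x_d^2$ gives $D=O_d(t^{d-1})$.
A basis of $P_\Q$ has an invertible rational matrix of values at some $D$ points, so it is also a basis of $P_K$.
By density and \eqref{eq:moments}, $\sigma$ is a well-defined rational linear form on $P_\Q$. We extend it linearly to $P_K$.
For $K=\R$ or $\Q_p$, each element of $P_K$ extends uniquely to a polynomial function on $S(K)$.

\paragraph{Signed, weighted and approximate designs.}
A \emph{signed design} is a finitely supported function $w:X\to\Z$ such that
\begin{equation}\label{eq:design}
\sum_xw(x)f(x)=W\sigma(f)\quad(f\in P_\Q),\qquad\text{where }W=\sum_xw(x).
\end{equation}
We call $W$ its \emph{mass}. The identity then holds for all $f\in P_K$.
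Signed designs form an additive group, which is preserved by rational orthogonal maps.
A nonzero signed design is a \emph{weighted design} if $w\ge0$. It is a rational $t$-design if its values lie in $\{0,1\}$.

An \emph{$\eta$-approximate design} is a finitely supported probability distribution $\nu$ on $X$, with real probabilities, such that
\[
|\nu(g)-\sigma(g)|\le\eta\|g\|\qquad\text{for every real polynomial $g$ of degree at most $2t$.}
\]
Here $\nu(g)$ is the expectation of $g$. Note that the degree is doubled.

\paragraph{Rational rotations.}
Put $c(x)=x_1+ix_2$. An element $z\in\Q(i)$ with $z\bar z=1$ acts on $X$ as a rational rotation $x\mapsto z\cdot x$, which multiplies $c(x)$ by $z$ and fixes the other coordinates.
For each prime $p\equiv1\pmod4$, fix a factorization $p=\pi_p\bar\pi_p$ in $\Z[i]$ and put
\[
\zeta_p=\pi_p/\bar\pi_p=\pi_p^2/p.
\]
The valuation of $\zeta_p$ is $1$ at $\pi_p$ and $0$ at $\pi_q$ for $q\ne p$. Hence the $\zeta_p$ generate a free abelian group.

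Let $Y\subseteq X$ be finite, with $c(x)\ne0$ on $Y$.
A prime $p\equiv1\pmod4$ is \emph{fresh for $Y$} if $c(x)$ has valuation $0$ at $\pi_p$ for all $x\in Y$.
A point of denominator $q$ excludes only primes dividing the positive integer $q\,|qc(x)|^2\le q^3$.

\paragraph{The local invariants.}
Write $v_p$ for the $p$-adic valuation. Call $f\in P_{\Q_p}$ \emph{$p$-integral} if $f(X)\subseteq\Z_p$. By density, this is equivalent to $f(S(\Q_p))\subseteq\Z_p$. Define
\begin{equation}\label{eq:N0}
e_p=\sup\{-v_p(\sigma(f)):f\text{ is $p$-integral}\},\qquad N_0(d,t)=\prod_pp^{e_p}.
\end{equation}
The constant function $1$ shows that $e_p\ge0$.
If a signed design has mass $W\ne0$, then \eqref{eq:design} gives $W\sigma(f)\in\Z_p$ for every $p$-integral $f$. Therefore
\begin{equation}\label{eq:necessary}
e_p\le v_p(W)\qquad\text{for every prime }p.
\end{equation}
In particular, Theorem~\ref{thm:main-existence} implies that $N_0(d,t)$ is finite.

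\section{Construction of Rational Designs}
\subsection{Overview of the construction}

We list the four ingredients here and prove them in the subsections that follow.
The first provides rational points, with weights that are only approximately correct.

\begin{lemma}\label{lem:approx}
Put $Q=\lceil12\sqrt d\,Dt\rceil$. There is a $\frac1{3D}$-approximate design all of whose points have $x_1\ne0$ and denominator at most $5Q^2$.
The proof is given in Section~\ref{sec:reweight}.
\end{lemma}

We keep the support of this design and discard its weights. The accuracy needed to find exact weights depends only on $D$.

\begin{theorem}\label{thm:reweight}
Let a finite set $Y\subseteq X$ contain the support of an $\eta$-approximate design with $\eta<\frac1{2D}$.
\begin{enumerate}
\item[(a)] There is a weighted design whose support is exactly $Y$.
\item[(b)] If all denominators in $Y$ are at most $H$, then some weighted design is supported on at most $D$ points of $Y$ and has mass at most $DH^t\bigl(2D(d+t)^tH^t\bigr)^D$.
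\end{enumerate}
Part (a) is proved in Section~\ref{sec:reweight} and part (b) in Appendix~\ref{app:weights}.
\end{theorem}

Suppose that a point has weight $w(x)$. We will rotate each of its $w(x)$ copies by a different set of rotations.
This preserves the design property provided that polynomials cannot tell those sets apart.
For that purpose, the only features of a set of rotations that matter are its power sums.

\begin{lemma}\label{lem:trade}
Let $p,q\le R$ be distinct primes congruent to $1$ modulo $4$, and let $k\ge(7t^2\log_2R)^4$ be an integer.
The group generated by $\zeta_p$ and $\zeta_q$ contains disjoint sets $U,V$ of size $k$ such that
\[
\sum_{z\in U}z^j=\sum_{z\in V}z^j\qquad(-t\le j\le t).
\]
The proof is given in Section~\ref{sec:trade}.
\end{lemma}

\begin{theorem}\label{thm:split}
Let $w$ be a weighted design of mass $W$ with $c(x)\ne0$ on its support, and let $m\ge1$ satisfy $2^m\ge\max w$.
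Suppose that at least $2m$ primes up to $R$ are fresh for $\supp w$.
Then, for every integer $k\ge(7t^2\log_2R)^4$, there is a rational $t$-design with exactly $k^mW$ points, all satisfying $c(x)\ne0$.
The proof is given in Section~\ref{sec:split}.
\end{theorem}

\subsection{From an approximate design to exact weights}
\label{sec:reweight}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Every $x\in S(\R)$ equals $\pm\xi(u)$ for some real $u$ with $|u|\le1$.
Round each coordinate of $u$ to a multiple of $1/Q$, moving it by at most $1/Q$ and making the first coordinate nonzero.
Call the result $u'$, and let $x'=\pm\xi(u')$ with the same sign. We fix a measurable rule for these choices.

We have $|u'|\le2$ and $x'_1\ne0$. The denominator of $x'$ divides $Q^2+|Qu'|^2\le5Q^2$.
The map $\xi$ stretches lengths by the factor $2/(1+|u|^2)\le2$, so the spherical distance from $x$ to $x'$ is at most $2\sqrt d/Q$.

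Let $\nu$ be the law of $x'$ when $x$ is uniform.
A polynomial $g$ of degree at most $2t$ restricts to a trigonometric polynomial of degree at most $2t$ on every great circle. Bernstein's inequality (Appendix~\ref{app:background}) gives
\[
|\nu(g)-\sigma(g)|\le2t\|g\|\cdot\frac{2\sqrt d}{Q}\le\frac{\|g\|}{3D}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reweight}(a)]
Let $\phi_1,\dots,\phi_D$ be an orthonormal basis of $P_\R$ for the inner product $\sigma(fg)$.
The function $\sum_j\phi_j^2$ does not depend on the basis, so it is rotation invariant and equals its mean $D$.
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sup}
\|f\|^2\le D\,\sigma(f^2)\qquad(f\in P_\R).
\end{equation}

We claim that no nonzero $f\in P_\R$ has $\sigma(f)=0$ and $f\le0$ on $Y$.
Otherwise, scale $f$ so that $\|f\|=1$, and let $\nu$ be the approximate design. Since $f^2\le-f$ on $Y$,
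\[
\frac1D-\eta\le\sigma(f^2)-\eta\le\nu(f^2)\le-\nu(f)\le\eta.
\]
This contradicts $\eta<\frac1{2D}$.

By Stiemke's lemma (Appendix~\ref{app:background}), there are real numbers $w(x)>0$, for $x\in Y$, with $\sum_xw(x)f(x)=0$ for all $f\in P_\R$ of mean zero.
These linear equations are defined over $\Q$, so their rational solutions are dense among their real solutions.
Take a positive rational solution and clear denominators. Applying the equations to $f-\sigma(f)$ gives \eqref{eq:design}.
\end{proof}

\subsection{Rotation sets with equal power sums}
\label{sec:trade}

Let $G\cong\Z^2$ be the group generated by $\zeta_p$ and $\zeta_q$.
A \emph{trade} is a nonzero, finitely supported function $\tau:G\to\{-1,0,1\}$ with $\sum_z\tau(z)z^j=0$ for $0\le j\le t$.
By the case $j=0$, it takes the values $1$ and $-1$ equally often. We call this common count its \emph{size}.
Negatives and translates of trades are trades.

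\begin{proof}[Proof of Lemma~\ref{lem:trade}]
Put $L=\lfloor3t^2\log_2(pq)\rfloor+1$, so that $L\le7t^2\log_2R$.
Consider the $L^2$ elements $\zeta_p^a\zeta_q^b$ with $0\le a,b<L$, and let $A$ range over their $2^{L^2}$ subsets.

For $1\le j\le t$, the number $(pq)^{jL}\sum_{z\in A}z^j$ is a Gaussian integer of modulus at most $L^2(pq)^{jL}$.
It therefore takes at most $(3L^2(pq)^{jL})^2$ values. The cardinality of $A$ takes at most $3L^2$ values.
Using $3L^2\le4^L$ and $pq>2^6$, the number of possible vectors $(\sum_{z\in A}z^j)_{0\le j\le t}$ is at most
\[
(3L^2)^{2t+1}(pq)^{Lt(t+1)}\le2^{6tL}(pq)^{2t^2L}\le(pq)^{3t^2L}<2^{L^2}.
\]
Hence two distinct subsets have the same vector. The difference of their indicator functions is a trade $\tau$, of some size $k_0\le L^2/2$.

It remains to adjust the size. Order $G$ lexicographically by the exponents of $\zeta_p$ and $\zeta_q$.
Choose a translate $\tau'$ of $\tau$ or $-\tau$ whose least support element is the greatest support element of $\tau$, and which has the opposite sign there.
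The two supports meet only in that element, so $\tau+\tau'$ is a trade of size $2k_0-1$.

The integers $k_0$ and $2k_0-1$ are coprime, so every integer $k\ge2k_0^2$ is a nonnegative integer combination of them. Our $k$ satisfies $k\ge L^4\ge2k_0^2$.
Adding translates with disjoint supports gives a trade of size $k$.
Let $U$ and $V$ be the sets where it equals $1$ and $-1$. The identities for negative $j$ follow by complex conjugation.
\end{proof}

\subsection{Removing the weights}
\label{sec:split}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Divide $2m$ fresh primes into $m$ pairs. Apply Lemma~\ref{lem:trade} to the $\ell$th pair, and call the resulting sets $U_{\ell,0}$ and $U_{\ell,1}$.
For $b\in\{0,1\}^m$, define
\[
U_b=\{z_1z_2\cdots z_m:\ z_\ell\in U_{\ell,b_\ell}\text{ for all }\ell\}.
\]
The pairs of primes are disjoint, so a product $z_1\cdots z_m$ determines its factors.
Consequently the $2^m$ sets $U_b$ are pairwise disjoint, and each has $k^m$ elements.
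Their power sums factor as
\[
\sum_{z\in U_b}z^j=\prod_{\ell=1}^m\ \sum_{z\in U_{\ell,b_\ell}}z^j,
\]
which does not depend on $b$ when $|j|\le t$.

For $f\in P_\Q$ and $x\in X$, the function $z\mapsto f(z\cdot x)$ is a linear combination of the powers $z^j$ with $|j|\le t$, because $\bar z=z^{-1}$.
Writing $U_{\mathbf0}$ for the set indexed by the zero string, we obtain
\begin{equation}\label{eq:exchange}
\sum_{z\in U_b}f(z\cdot x)=\sum_{z\in U_{\mathbf0}}f(z\cdot x)\qquad(b\in\{0,1\}^m).
\end{equation}

For each $x\in\supp w$, choose a set $B_x\subseteq\{0,1\}^m$ with $w(x)$ elements. Put
\[
A=\{z\cdot x:\ x\in\supp w,\ b\in B_x,\ z\in U_b\}.
\]
All these points lie in $X$, and $c$ does not vanish on them.

We check that they are distinct. Suppose that $z\cdot x=z'\cdot x'$. Then $z/z'=c(x')/c(x)$.
By freshness, the right side has valuation $0$ at $\pi_p$ for each of the $2m$ chosen primes $p$.
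The left side is a product of powers of the corresponding $\zeta_p$, and those valuations are its exponents.
So $z=z'$, and then $x=x'$. The string $b$ is determined by $z$. Thus $|A|=k^mW$.

Finally, apply \eqref{eq:exchange}, and then apply \eqref{eq:design} to the polynomial $x\mapsto f(z\cdot x)$, whose mean is $\sigma(f)$:
\[
\sum_{y\in A}f(y)=\sum_xw(x)\sum_{z\in U_{\mathbf0}}f(z\cdot x)=\sum_{z\in U_{\mathbf0}}W\sigma(f)=|A|\,\sigma(f).\qedhere
\]
\end{proof}

\subsection{Choosing the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:main-existence}]
Apply Theorem~\ref{thm:reweight}(b) to the support of the design in Lemma~\ref{lem:approx}, with $H=5Q^2=t^{O_d(1)}$.
We obtain a weighted design $w$ on at most $D$ points, all with $c(x)\ne0$. Its mass $W$ satisfies
\[
\log W=O_d(Dt\log t)=O_d(t^d\log t).
\]
Put $m=\lceil\log_2W\rceil+1$. At most $3D\log_2H$ primes congruent to $1$ modulo $4$ fail to be fresh for $\supp w$.
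By the prime number theorem in progressions, there are $2m$ fresh primes below some $R=t^{O_d(1)}$.
Take $k=\lceil(7t^2\log_2R)^4\rceil$, so that $\log k=O_d(\log t)$.
Theorem~\ref{thm:split} gives a rational $t$-design of size $k^mW=\exp(O_d(t^d\log^2t))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
Take a rational $2k$-design. The mean of $x\mapsto\langle x,y\rangle^{2k}$ is $\sigma(x_1^{2k})|y|^{2k}$ by rotation invariance, and $\sigma(x_1^{2k})$ is a positive rational.
Multiply all points by a common denominator.
\end{proof}

\section{Sizes of Rational Designs}
\label{sec:sizes}
\subsection{Overview}
\label{sec:size-overview}

The obstruction \eqref{eq:necessary} is already visible on the circle at strength $4$.
In a primitive Pythagorean triple, the product of the legs is divisible by $12$ and the hypotenuse is prime to $6$.
Hence $x_1^2x_2^2/144$ is both $2$-integral and $3$-integral. Its mean is $1/1152$, so $1152=2^73^2$ divides the size of every rational $4$-design.

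For signed designs there is no other obstruction.

\begin{lemma}\label{lem:signed}
There is a signed design of mass $N_0(d,t)$.
The proof is given in Section~\ref{sec:signed}.
\end{lemma}

The value of $e_p$ depends on whether $|x|^2$ is \emph{isotropic} over $\Q_p$, that is, whether it has a nontrivial zero.

\begin{lemma}\label{lem:isotropic}
If $|x|^2$ is isotropic over $\Q_p$, then $e_p=0$.
The proof is given in Section~\ref{sec:isotropic}.
\end{lemma}

The remaining cases are $p=2$ with $d\le4$, and $p\equiv3\pmod4$ with $d=2$ (Appendix~\ref{app:background}).

\begin{lemma}\label{lem:two}
If $d\le4$, then $e_2\le4t+1$. If $d\in\{3,4\}$, then $e_2\ge\lfloor t/10\rfloor$.
The proof is given in Section~\ref{sec:two}.
\end{lemma}

\begin{lemma}\label{lem:circle}
Let $d=2$ and $p\equiv3\pmod4$, and put $k=\lfloor t/(p+1)\rfloor$. Then
\[
2k-\log_pt\le e_p\le\frac{2kp}{p-1}.
\]
The proof is given in Section~\ref{sec:circle}.
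\end{lemma}

\subsection{A signed design of minimum positive mass}
\label{sec:signed}

\begin{proof}[Proof of Lemma~\ref{lem:signed}]
The masses of signed designs form a subgroup of $\Z$, which lies in $N_0(d,t)\Z$ by \eqref{eq:necessary}.
It is enough to find, for each prime $p$, a signed design whose mass has valuation $e_p$.

Enumerate $X$. Regard $\sigma$ and the evaluations $f\mapsto f(x)$ as rational vectors in the dual of $P_{\Q_p}$.
Let $M_n$ be the $\Z_p$-span of the first $n$ evaluations. For all $n$ from some $n_0$ on, this is a lattice of rank $D$.
Its dual lattice $M_n^*$ consists of the $f\in P_{\Q_p}$ that are integral at the first $n$ points.

Suppose that $p^{e_p}\sigma\notin M_n$ for every $n\ge n_0$.
By lattice duality, there are $f_n\in M_n^*$ with $v_p(\sigma(f_n))\le-e_p-1$.
All of them lie in the compact set $M_{n_0}^*$, so a subsequence converges to some $f$.
This limit is integral at every point of $X$ and satisfies $v_p(\sigma(f))\le-e_p-1$. That contradicts the definition of $e_p$.

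Hence $p^{e_p}\sigma\in M_n$ for some $n\ge n_0$.
Choose a basis of the $\Z$-span of the first $n$ evaluations. It is also a $\Z_p$-basis of $M_n$.
The coordinates of $p^{e_p}\sigma$ in this basis are rational and lie in $\Z_p$.
So for some integer $u$ prime to $p$, the form $up^{e_p}\sigma$ is an integer combination of evaluations.
Testing on $f=1$ shows that this combination is a signed design of mass $up^{e_p}$.
\end{proof}

\subsection{Isotropic primes}
\label{sec:isotropic}

\begin{proof}[Proof of Lemma~\ref{lem:isotropic}]
We show that every $p$-integral $f$ is constant on $S(\Q_p)$. Its mean is then that constant, which lies in $\Z_p$.
Recall that a polynomial bounded on $\Q_p^r$ is constant, and so is a Laurent polynomial bounded on $\Q_p^\times$.

There are linear coordinates $(a,b,y)$, with $y\in\Q_p^{d-2}$, in which $|x|^2=ab+F(y)$ for a quadratic form $F$ (Appendix~\ref{app:background}).
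For fixed $a\ne0$, the function
\[
y\longmapsto f\bigl(a,(1-F(y))/a,y\bigr)
\]
is a bounded polynomial. It therefore equals its value $f(a,1/a,0)$ at $y=0$.
This value is a bounded Laurent polynomial in $a$, hence a constant $C$. Thus $f=C$ at all points with $a\ne0$.

At a point with $a=0$ we have $F(y)=1$. The polynomial $b\mapsto f(0,b,y)$ is bounded, so
\[
f(0,b,y)=f(0,0,y)=\lim_{a\to0}f(a,0,y)=C.\qedhere
\]
\end{proof}

\subsection{The prime \texorpdfstring{$2$}{2}}
\label{sec:two}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
\emph{Upper bound.}
Let $f$ be $2$-integral and put $k=\lfloor t/2\rfloor$.
Multiplying homogeneous components by powers of $|x|^2$, write $f(x)+f(-x)$ on the sphere as a homogeneous polynomial $F$ of degree $2k$.
Then $F$ is $2$-integral and $\sigma(F)=2\sigma(f)$.

For $z\in\Z_2^{d-1}$, the vector $y=(1,4z)$ has $|y|^2\equiv1\pmod8$. So $|y|^2=r^2$ for a unit $r\in\Z_2$, and
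\[
F(1,4z)=r^{2k}F(y/r)\in\Z_2.
\]
By Newton's interpolation formula, $F(1,4z)$ is a $\Z_2$-combination of products $\prod_j\binom{z_j}{a_j}$ with $\sum_ja_j\le2k$.
Since $v_2(a!)\le a$, its coefficients as a polynomial in $z$ have valuation at least $-2k$.
Removing the powers of $4$, the coefficients of $F$ have valuation at least $-6k$.

The denominator in \eqref{eq:moments} is $2^kk!$ for $d=2$, is odd for $d=3$, and is $2^k(k+1)!$ for $d=4$. Its valuation is at most $2k$ in each case.
Therefore $v_2(\sigma(f))\ge-8k-1\ge-4t-1$.

\emph{Lower bound for $d=3$.}
A sum of three integer squares, not all even, is not divisible by $4$. So every point of $X$ has odd denominator.
Put $k=\lfloor t/10\rfloor$ and
\[
f=2^{-6k}x_1^{6k}(1-x_1^2)^{2k}.
\]
Either $x_1\in2\Z_2$ or $1-x_1^2\in8\Z_2$, so $f$ is $2$-integral.
The coordinate $x_1$ is uniform on $[-1,1]$, and
\[
\int_0^1s^{2a}(1-s^2)^b\,ds=\frac{2^bb!}{(2a+1)(2a+3)\cdots(2a+2b+1)}.
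\]
Taking $a=3k$ and $b=2k$ gives $v_2(\sigma(f))\le-6k+4k$. Thus $e_2\ge2k$.

\emph{Lower bound for $d=4$.}
A sum of four integer squares, not all even, is not divisible by $8$. So no denominator is divisible by $4$, and $y=2x_1$ lies in $\Z_2$.
Then $y^3-3y\in2\Z_2$. With $k=\lfloor t/6\rfloor$, the polynomial $f=4^{-k}(y^3-3y)^{2k}$ is $2$-integral.

Write $x_1=\cos\theta$. Then $y^3-3y=2\cos3\theta$, and $\theta$ has density $(1-\cos2\theta)/\pi$ on $[0,\pi]$.
All frequencies of $(2\cos3\theta)^{2k}$ are multiples of $6$, so only its constant term contributes to the mean.
Hence $\sigma(f)=4^{-k}\binom{2k}k$. The valuation $v_2\binom{2k}k$ is the binary digit sum of $k$, which is at most $k$. Thus $e_2\ge k$.
\end{proof}

\subsection{Odd primes on the circle}
\label{sec:circle}

\begin{proof}[Proof of Lemma~\ref{lem:circle}]
The field $\Q_p(i)$ is the unramified quadratic extension of $\Q_p$, with residue field $\mathbb F_{p^2}$.
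Identify $S(\Q_p)$ with the elements $z=x_1+ix_2$ of norm $1$. These are units, and $z^{p+1}\equiv z\bar z=1\pmod p$.
Every $f\in P_{\Q_p}$ has the form $\sum_{|j|\le t}f_jz^j$ with $f_j\in\Q_p(i)$, and $\sigma(f)=f_0$.

\emph{Lower bound.}
The function
\[
f=p^{-2k}(1-z^{p+1})^k(1-z^{-p-1})^k
\]
is a rational polynomial in $x_1,x_2$ of degree at most $t$. It is $p$-integral and has mean $p^{-2k}\binom{2k}k$.
Every prime power dividing $\binom{2k}k$ is at most $2k\le t$. Hence $e_p\ge2k-\log_pt$.

\emph{Upper bound.}
Let $\gamma\in\Z_p[i]$ lift a generator of $\mathbb F_{p^2}^\times$, and put $g=\gamma/\bar\gamma$. Then $g$ has norm $1$ and has order $p+1$ modulo $p$.
If $g^{p+1}\equiv1\pmod{p^2}$, multiply $g$ by $(1+pi)/(1-pi)$. We may thus assume that $v_p(g^{p+1}-1)=1$.
Since $p$ is odd, it follows that $v_p(g^j-1)=1+v_p(j)$ when $p+1$ divides $j$, and that $v_p(g^j-1)=0$ otherwise.

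The polynomial
\[
A(y)=\prod_{j=1}^t(y-g^j)(y-g^{-j})=\sum_na_ny^n
\]
has coefficients in $\Z_p$. For every $p$-integral $f$,
\[
A(1)f_0=\sum_{|j|\le t}f_jA(g^j)=\sum_na_nf(g^n)\in\Z_p.
\]
Therefore $e_p\le v_p(A(1))=2k+2v_p(k!)\le2kp/(p-1)$.
\end{proof}

\subsection{Realizing all large multiples}

\begin{proof}[Proof of Theorem~\ref{thm:main-size}]
Write $N_0=N_0(d,t)$. Every size is a multiple of $N_0$ by \eqref{eq:necessary}.

\paragraph{Two weighted designs.}
Let $s$ be a signed design of mass $N_0$, given by Lemma~\ref{lem:signed}.
Let $Y$ be the union of $\supp s$ and the support of the design in Lemma~\ref{lem:approx}.
Theorem~\ref{thm:reweight}(a) gives a weighted design $w$ with support $Y$.
After multiplying $w$ by a large integer, $w+s$ is also a weighted design.
Their masses are $W$ and $W+N_0$, where $N_0$ divides $W$.

We may assume that $c(x)\ne0$ on $Y$. To see this, reflect $x$ in the hyperplane orthogonal to a vector $v$.
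The first coordinate of the image, multiplied by $|v|^2$, is $x_1|v|^2-2\langle x,v\rangle v_1$.
This is a nonzero polynomial in $v$ for each $x\in Y$. So one rational $v$ makes all these coordinates nonzero, and we apply that reflection to $w$ and $s$.

\paragraph{The semigroup of sizes.}
Let $\mathcal S$ be the set of sizes of rational $t$-designs on which $c$ does not vanish.
If $A$ and $A'$ are two such designs and $p$ is fresh for $A\cup A'$, then $A$ and $\zeta_p\cdot A'$ are disjoint. Their union is again such a design.
Thus $\mathcal S$ is closed under addition.

By Theorem~\ref{thm:split}, there is an $m$ such that $\mathcal S$ contains $k^mW$ and $k^m(W+N_0)$ for all large $k$.
Using two consecutive values of $k$, the greatest common divisor of $\mathcal S$ is $\gcd(W,W+N_0)=N_0$.
A set of positive integers closed under addition contains all large multiples of its greatest common divisor.

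\paragraph{The value of $N_0$.}
For $d\ge5$, the form $|x|^2$ is isotropic at every prime, so $N_0=1$ by Lemma~\ref{lem:isotropic}.
For $d\in\{3,4\}$, only $p=2$ contributes, and Lemma~\ref{lem:two} gives the stated bounds.

For $d=2$, the prime $2$ contributes $O(t)$ to $\log N_0$.
By Lemmas~\ref{lem:isotropic} and~\ref{lem:circle}, the only other contributions come from primes $p\equiv3\pmod4$ with $p<t$. Each of them satisfies
\[
\frac{2t\log p}{p+1}-2\log p-\log t\ \le\ e_p\log p\ \le\ \frac{2t\log p}{p-1}.
\]
There are $O(t/\log t)$ such primes, and the sum of $(\log p)/p$ over them is $\frac12\log t+O(1)$.
Replacing $p\pm1$ by $p$ changes that sum by $O(1)$. Summing the inequalities gives $\log N_0=t\log t+O(t)$.
\end{proof}

\section{Conclusion}
Rational spherical designs exist in every dimension and strength, and their large sizes are governed by $p$-adic conditions alone.
The smallest size is exponential in a power of $t$ for $d\le4$, but our upper and lower bounds do not agree on that power.
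For $d\ge5$ no divisibility obstruction remains, and we leave open whether polynomially many points suffice.

\appendix

\section{Background Results}\label{app:background}

\paragraph{Bernstein's inequality \citep{zygmund1959}.}
A real trigonometric polynomial $T$ of degree at most $n$ satisfies $\max|T'|\le n\max|T|$.

\paragraph{Stiemke's lemma \citep{schrijver1986}.}
Let $a_1,\dots,a_n$ be vectors in a finite-dimensional real vector space.
Either $\sum_jw_ja_j=0$ for some numbers $w_j>0$, or some linear form is nonpositive on every $a_j$ and negative on at least one.

\paragraph{Quadratic forms over $\Q_p$ \citep{serre1973}.}
The sum of $d$ squares is isotropic over $\Q_p$ exactly in the following cases: $d\ge5$; $d\in\{3,4\}$ and $p$ is odd; $d=2$ and $p\equiv1\pmod4$.
A nondegenerate isotropic form is equivalent to $ab+F(y)$ for some quadratic form $F$.
A unit of $\Z_2$ is a square if and only if it is congruent to $1$ modulo $8$.

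\paragraph{Primes in progressions \citep{montgomery2007}.}
For $a\in\{1,3\}$, the number of primes $p\le R$ with $p\equiv a\pmod4$ is asymptotic to $R/(2\log R)$.
The sum of $(\log p)/p$ over these primes is $\frac12\log R+O(1)$.

\section{A bound on the integer weights}\label{app:weights}

The argument is the determinant estimate for a basic solution, used in the same role by \citet{cheval2026}.

\begin{proof}[Proof of Theorem~\ref{thm:reweight}(b)]
Choose a basis of $P_\Q$ consisting of $1$ and $D-1$ monomials $\mu$.
By \eqref{eq:moments}, their means have a common denominator $\Delta\le(d+t)^t$.
For $x\in Y$ with denominator $q_x$, put
\[
a_x=\Delta\,q_x^t\,\bigl(\mu(x)-\sigma(\mu)\bigr)_\mu\in\Z^{D-1}.
\]
Its entries have absolute value at most $E=2(d+t)^tH^t$.
By part (a), the system $\sum_xy_xa_x=0$ has a nonzero nonnegative solution. Take one whose support is minimal, and let $r$ be the size of that support.

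The linear relations among the $r$ supporting vectors form a one-dimensional space.
Otherwise we could move along a second relation until a coefficient vanishes, contradicting minimality.
So these vectors have rank $r-1$, and $r\le D$.

By Cramer's rule, the relation is proportional to a vector of signed minors of order $r-1$.
We may therefore take the $y_x$ to be positive integers bounded by $(r-1)!\,E^{r-1}\le(DE)^D$.
The weights $w(x)=y_xq_x^t$ satisfy \eqref{eq:design}, and their sum is at most $DH^t(DE)^D$.
\end{proof}

\end{document}
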